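\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand\dem{\noindent\textbf{Proof: }}
\newcommand\Def{\noindent\textbf{Definition: }}
\newcommand\rem{\noindent\textbf{Remark: }}
\newcommand\step[1]{\medskip\noindent$\bullet$ \textit{#1:}}
\newcommand\T{\mathbb{T}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\bK{\mathbf{K}}
\newcommand\bL{\mathbf{L}}
\newcommand\bU{\mathbf{U}}
\newcommand\cL{\mathcal{L}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cK{\mathcal{K}}
\newcommand\cA{\mathcal{A}}
\newcommand\cM{\mathcal{M}}

\title{Absolutely continuous spectrum without reducibility for smooth Schr\"odinger cocycles with a diophantine frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

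\begin{document}
\maketitle

\textbf{Abstract:} For a smooth potential with one diophantine frequency, almost every Schr\"odinger cocycle either has a positive Lyapunov exponent or is reducible. We show that this dichotomy of Avila and Krikorian is false with two or more frequencies. There are diophantine vectors and arbitrarily small $C^\infty$ potentials such that, on the whole spectrum except a set of small measure, the cocycle is bounded, is not almost reducible, and is not reducible even by a measurable conjugation. The Schr\"odinger operator then has absolutely continuous spectrum without Bloch waves.

\section{Introduction}

Let $V$ be a real function on $\T^d=\R^d/\Z^d$ and let $\alpha\in\T^d$. The eigenvalue equation of the operator
$$(\mathcal H_\theta u)_j=u_{j+1}+u_{j-1}+V(\theta+j\alpha)u_j$$
on $\ell^2(\Z)$ is solved by the iterates of the \textit{Schr\"odinger cocycle}:
$$A(\theta)=A_{E,V}(\theta)=\begin{pmatrix}E-V(\theta)&-1\\1&0\end{pmatrix},\qquad A^{(q)}(\theta)=A(\theta+(q-1)\alpha)\cdots A(\theta).$$

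\noindent A map $B$, defined on $\T^d$ or on a finite cover $\R^d/N\Z^d$, \textit{conjugates} $A$ to $B(\theta+\alpha)^{-1}A(\theta)B(\theta)$. The cocycle is \textit{reducible} if it has a constant conjugate. It is \textit{almost reducible} in $C^k$ if its conjugates by $C^k$ maps on the double torus accumulate on a constant in $C^k$. A \textit{Bloch wave} is a non-zero measurable $\mathbb C^2$-valued map $u$ on a finite cover such that, for some $z\in\mathbb C$,
\begin{equation}\label{bloch}A(\theta)u(\theta)=z\,u(\theta+\alpha)\quad\text{almost everywhere.}\end{equation}
A cocycle which is reducible, even by a measurable map, has a Bloch wave.

\bigskip
\noindent Suppose that $\alpha$ is diophantine. Absolutely continuous spectrum is then known to come from reducibility in two situations.
\begin{itemize}
\item \textit{Any $d$, and $V$ small in terms of the diophantine constants of $\alpha$.} After Dinaburg and Sinai \cite{DiS}, Eliasson \cite{El} proved almost reducibility for all energies, and reducibility for almost all, in the analytic case. Chavaudret \cite{Ch} extended this to finitely differentiable systems. For discrete time and for spectral applications, see \cite{CCYZ,CG,Ca,CLW}.
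\item \textit{$d=1$, and any $V\in C^\infty$.} For almost every $E$, either the Lyapunov exponent is positive or the cocycle is smoothly reducible. This is the theorem of Avila and Krikorian \cite{AK}, extended from a full measure set of frequencies to all diophantine ones by Fayad and Krikorian \cite{FK1}. It builds on Krikorian's result \cite{Kr} that bounded cocycles with a diophantine rotation number are reducible. Versions for all irrational $\alpha$ are in \cite{AFK,AF}.
\end{itemize}

\noindent The second result says that, with one frequency, the perturbative theory accounts for all of the absolutely continuous spectrum. Its proof uses a renormalization scheme which is not available for $d\geq2$, where much less is understood (see \cite{FK2}). To our knowledge, it was open whether the dichotomy holds there. Bourgain's small two-frequency potentials with point spectrum \cite{Bo} do not contradict it. Neither do the non-reducible cocycles of \cite{El,KXZ}, which are almost reducible and have exceptional rotation numbers. We prove that it fails.

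\begin{thm}\label{main} Let $d\geq2$, $r\in\mathbb N$, $\varepsilon>0$, and let $\mathcal U\subset\T^d$ be open and non-empty. There exist a diophantine vector $\alpha\in\mathcal U$, a potential $V\in C^\infty(\T^d,\R)$ with $\|V\|_{C^r}<\varepsilon$, and a Borel set $\mathcal E\subset[-2,2]$ of measure greater than $4-\varepsilon$, such that for all $E\in\mathcal E$:
\begin{enumerate}
\item $A_{E,V}$ is continuously conjugated to an $SO(2)$-valued cocycle; in particular its iterates are uniformly bounded and its Lyapunov exponent is zero;
\item $A_{E,V}$ has no Bloch wave, so it is not reducible, even measurably;
\item its fibered rotation number is diophantine with respect to $\alpha$, and it is not almost reducible in $C^\infty$, nor in $C^k$ for $k\geq k_0(\alpha)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{spec} For every $\theta$, the maximal spectral measure of $\mathcal H_\theta$ is equivalent to Lebesgue measure on $\mathcal E$. However, no $E\in\mathcal E$ is an eigenvalue of any of the Aubry dual operators $\psi\mapsto\hat V*\psi+2\cos(2\pi(x+k\cdot\alpha))\psi_k$ on $\ell^2(\Z^d)$.
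\end{cor}

\rem The vectors $\alpha$ obtained here have a large diophantine exponent and form a set of measure zero, and the construction does not give an analytic potential. We do not decide the dichotomy for almost every $\alpha$, or for analytic $V$.

\bigskip
\noindent The potential is a sum of trigonometric polynomials. After $n$ terms, the cocycle is conjugated, up to a very small error, to a rotation whose angle depends on one variable $K_n\cdot\theta$, where $\lambda_n=K_n\cdot\alpha \bmod 1$ is small. The conjugation which makes this angle constant is bounded but oscillates rapidly. It spreads each Fourier mode of a later perturbation over about $1/\lambda_n$ modes, each of relative size about $\lambda_n^{1/2}$.

\noindent Consequently a perturbation of size $\lambda_n^{1/2+o(1)}$ and degree $\lambda_n^{-o(1)}$, which is small in $C^\infty$, acts at frequencies of order $1/\lambda_n$. For most energies, its second order effect is a new rotation depending on $K_{n+1}\cdot\theta$, with $|K_{n+1}|=\lambda_n^{-1+o(1)}$. Since $K_{n+1}$ is so long, $\lambda_{n+1}$ can be a large power of $\lambda_n$ while $\alpha$ remains diophantine, and the process can be repeated.

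\bigskip
\noindent Constructions by successive conjugations go back to Anosov and Katok \cite{AnK}. Avila \cite{Av} modulated potentials on successive, very widely separated scales while losing a summable set of energies. The removal of all non-resonant modes in one step is an idea of Hou and You \cite{HY}; we use it with a norm which allows perturbations of almost the size of the square root of the small divisor.

\subsection{Definitions and notations}

We write $|x|_\T$ for the distance from $x$ to $\Z$, and $e_k(\theta)=e^{2\pi ik\cdot\theta}$. Until Section \ref{appli}, $d=2$.

\bigskip
\Def The vector $\alpha$ is \textit{diophantine} with exponent $\tau$ if $|K\cdot\alpha|_\T\geq c_\alpha|K|^{-\tau}$ for some $c_\alpha>0$ and all $K\in\Z^d\setminus\{0\}$. A number $\rho$ is \textit{diophantine with respect to $\alpha$} if $(1+|K|)^{\tau}|2\rho-K\cdot\alpha|_\T$ is bounded away from $0$.

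\bigskip
\noindent By the Cayley transform we identify real $2\times2$ matrices with the real algebra $\mathbb A$ of matrices $\left(\begin{smallmatrix}a&b\\ \bar b&\bar a\end{smallmatrix}\right)$, and $SL(2,\R)$ with $SU(1,1)$. Rows and columns are indexed by $\pm1$. Rotations become $\Lambda(\rho)=\mathrm{diag}(e^{2\pi i\rho},e^{-2\pi i\rho})$. If $\mathsf N$ is the image of $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$, then
$$A_{E,V+f}=A_{E,V}(Id+f\mathsf N).$$
The letter $D$ denotes absolute constants. The positive constants $C,c$ are absolute in Section \ref{lemmas}. Later they may depend on an initial basis of $\Z^3$ and on a compact set of energies, both chosen once and for all.

\section{Lemmas on cocycles close to a rotation}\label{lemmas}

Fix $\alpha\in\T^2$, $\rho\in\R$ and a norm $w$ on $\R^2$.

\bigskip
\Def A \textit{mode} of $F:\T^2\to gl(2,\mathbb C)$ is a triple $(\sigma,\sigma',K)\in\{\pm1\}^2\times\Z^2$. Its \textit{position} is $K\cdot\alpha-(\sigma-\sigma')\rho\in\T$ and its \textit{mass} is $|\hat F_{\sigma\sigma'}(K)|e^{w(K)}$. Let $\mu_F$ be the measure on $\T$ which puts each mass at its position, and let $|F|=\mu_F(\T)$. For $0<\eta\leq1$, cut $\T$ into $\lceil1/\eta\rceil$ equal half-open arcs $I$ and set, for $x\in\T$,
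$$\|F\|_{\eta,x}^2=\sum_I\frac{\mu_F(I)^2}{\eta+\mathrm{dist}(I,x)},\qquad [Y]_\eta^2=\sum_I\mu_Y(I)^2\Big(1+\frac{\mathrm{dist}(I,0)}\eta\Big).$$

\noindent Moving $x$ or the positions by $O(\eta)$ changes these norms by a bounded factor. The following inequalities are immediate:
\begin{gather}
\mu_F([x-\eta,x+\eta])\leq C\eta^{1/2}\|F\|_{\eta,x}\leq C|F|,\qquad \|e_kF\|_{\eta,0}\leq Ce^{w(k)}\|F\|_{\eta,-k\cdot\alpha},\label{N1}\\
\|F\|_{\eta',x}\leq C(\eta/\eta')^{1/2}\|F\|_{\eta,x}\quad\text{if }\eta'\leq\eta.\label{N2}
\end{gather}

\begin{lem}\label{prod} Let $\kappa=(\log(3/\eta))^{1/2}$. Then $|Y|\leq C\kappa[Y]_\eta$, and
$$[YY']_\eta\leq C\kappa[Y]_\eta[Y']_\eta,\qquad\|FY\|_{\eta,x}+\|YF\|_{\eta,x}\leq C\kappa\|F\|_{\eta,x}[Y]_\eta.$$
\end{lem}

\dem Positions add under matrix multiplication, so $\mu_{FY}\leq\mu_F*\mu_Y$. Index the arcs by a cyclic group and let $\langle j\rangle=1+\mathrm{dist}(j,0)$. The sum of two arcs lies in two consecutive arcs. It is therefore enough to prove the inequalities for the convolution of sequences, with the norms $\|\langle j\rangle^{\pm1/2}y_j\|_{\ell^2}$.

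The first one is the Cauchy--Schwarz inequality. The second follows from the first, from $\langle i+j\rangle^{1/2}\leq\langle i\rangle^{1/2}+\langle j\rangle^{1/2}$ and from Young's inequality. The third is dual to the second. $\Box$

\bigskip
\noindent Call a mode \textit{resonant} if its position $x$ satisfies $|x|_\T\leq\eta$. Let $\cR$ be the projection on the resonant modes. Let $\cL$ delete these modes and divide the others by $e^{2\pi ix}-1$. Put
$$Y^+(\theta)=\Lambda(\rho)^{-1}Y(\theta+\alpha)\Lambda(\rho),\qquad\|F\|_*=\eta^{-1/2}\|F\|_{\eta,0}.$$
These operations preserve $\mathbb A$-valued functions, $\mu_{Y^+}=\mu_Y$, and
\begin{equation}\label{LR}(\cL X)^+-\cL X+\cR X=X,\qquad[\cL X]_\eta\leq C\|X\|_*,\qquad|\cR X|\leq C\eta\|X\|_*.\end{equation}

\begin{prop}\label{kam} Let $F$ be $\mathbb A$-valued, with $\|F\|_*\leq\delta$ and $\kappa\delta\leq c$. There exists an $\mathbb A$-valued $X$ with $\|X\|_*\leq2\delta$ such that $Y=\cL X$ satisfies
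$$(Id+Y(\cdot+\alpha))^{-1}\Lambda(\rho)(Id+F)(Id+Y)=\Lambda(\rho)(Id+\cR X).$$
Moreover,
\begin{enumerate}
\item the map $F\mapsto X-F$ is $C\kappa\delta$-Lipschitz for $\|\cdot\|_*$;
\item $\|X-F-F\,\cL F+(\cL F)^+\cR F\|_*\leq C\kappa^2\delta^3$;
\item $\|(Id+Y)^{-1}G(Id+Y)-G\|_{\eta,x}\leq C\kappa\delta\|G\|_{\eta,x}$ for all $G$ and $x$.
\end{enumerate}
\end{prop}

\dem By \eqref{LR}, the equation reads $X=F+F\,\cL X-(\cL X)^+\cR X$. By Lemma \ref{prod}, both bilinear terms have norm at most $C\kappa$ for $\|\cdot\|_*$. The contraction principle gives $X$ and properties 1 and 2. The Neumann series gives $[(Id+Y)^{-1}-Id]_\eta\leq C\delta$, so property 3 follows from Lemma \ref{prod}. $\Box$

\bigskip
\noindent The next lemma describes the Fourier coefficients of a rapidly oscillating rotation. Let $h$ be a real trigonometric polynomial on $\T$ with mean zero. Assume that $\sum|\hat h(j)|e^{|j|}$ is less than a small absolute constant, so that $|h|\leq\frac14$ for $|\mathrm{Im}\,u|\leq\frac1{2\pi}$ and the first five derivatives of $h$ are bounded by $1$ on $\T$. Let $\Theta'=h$, $R\geq1$, and
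$$e^{-2\pi iR\Theta(u)}=\sum_mJ_me^{2\pi imu},\qquad\text{so that }\sum_m|J_m|^2=1.$$

\begin{lem}\label{osc} Let $0<g\leq1$.
\begin{enumerate}
\item If $|m|>R$, then $|J_m|\leq e^{-|m|/2}$.
\item If at every $u$ one has $|h(u)+m/R|\geq g^2/2$ or $|h'(u)|\geq g$, then $|J_m|\leq Cg^{-4}R^{-1/2}$.
\item Suppose $g\leq c$, $\max h-\min h\geq40g$ and $g^{-D}\leq R\leq\exp(g^{-1/2})$. There is a set of integers $\cM\subset[-R/4,R/4]$, with diameter at least $g^2R/2$ and gaps at most $g^{-4}$, such that for all $m\in\cM$, $j\in\Z$ and $u\in\T$,
\begin{gather*}|J_m|\geq\tfrac12R^{-1/2},\qquad|J_{m-j}|\leq e^{|j|/2}|J_m|,\\ |h(u)+m/R|\leq2g^2\ \Rightarrow\ |h'(u)|>2g.\end{gather*}
\end{enumerate}
\end{lem}

\dem For 1, move the contour to $\mathrm{Im}\,u=\pm\frac1{2\pi}$.

For 2, the phase of the integral defining $J_m$ has derivative $-2\pi R(h+m/R)$. Cut $\T$ into $O(g^{-2})$ arcs of length at most $g^2/8$. On each of them, $|h+m/R|$ or $|h'|$ stays above $g^2/4$. Integration by parts in the first case, and van der Corput's lemma in the second, bound the integral over the arc by $Cg^{-2}R^{-1/2}$.

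For 3, call $v$ bad if $|h(u)-v|\leq2g^2$ and $|h'(u)|\leq2g$ for some $u$. A bad $v$ is within $4g^2$ of the value of $h$ at one of $\lceil1/g\rceil$ equally spaced points. Hence the range of $h$ contains an interval $\mathcal V$ of length $3g^2$ without bad values.

Let $m_0$ be an integer with $-m_0/R$ in the middle third of $\mathcal V$, and let $h(u_*)=-m_0/R$. Then $|h'|\geq g$ within distance $g$ of $u_*$. Put $t=\lceil g^{-3}\rceil$ and $\chi(u)=\cos^{2t}(\pi(u-u_*))$. We have $\chi\leq e^{-1/g}$ at distance at least $g/2$ from $u_*$. The stationary phase formula, applied after a cut-off at scale $g$, gives
$$\Big|\int_\T\chi(u)e^{-2\pi i(R\Theta(u)+m_0u)}du\Big|=(R|h'(u_*)|)^{-1/2}+O(g^{-D_0}R^{-1})\geq\tfrac12R^{-1/2},$$
where $D_0$ is absolute and we take $D>2D_0$. The Fourier coefficients of $\chi$ are supported in $[-t,t]$ and have $\ell^1$ norm $1$. So $|J_{m_1}|\geq\frac12R^{-1/2}$ for some $m_1$ within $t$ of $m_0$.

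Choose $m$ maximizing $|J_m|e^{-|m-m_1|/2}$. It satisfies both inequalities, and $|m-m_1|\leq2\log(2\sqrt R)\leq t$. In particular $-m/R\in\mathcal V$. Let $\cM$ be the set of the integers $m$ obtained as $m_0$ varies. $\Box$

\section{The frequency}

Write the elements of $\Z^3$ as $\bK=(K,j)$, with $K\in\Z^2$ the projection of $\bK$, and let $\omega(\bK)=K\cdot\alpha+j$. Every open cone of $\R^3$ contains a unimodular cone. By duality, we can fix a basis $(\bK_0,\bL_1,\bK_1)$ of $\Z^3$ in which $\mathbf e=(0,0,1)$ has positive coordinates, and such that $\alpha\in\mathcal U$ whenever $\omega\geq0$ on this basis. Fix also a compact set $\mathcal J\subset(-2,2)\setminus\{0\}$ of measure greater than $4-\varepsilon/2$.

\bigskip
\noindent\textbf{Parameters:} Let $p\geq\max(1000,3r+7)$ be an integer, large compared with the absolute constants $D$. Then let $b_1$ be a Fibonacci number, large in terms of all the previous choices. Let $b_{n+1}$ be the first Fibonacci number not less than $b_n^{p^3}$. Set $H_0=b_1^{1/p}$, $H_n=b_n^{p^2}$, and
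\begin{gather*}m_1=\ell_1=1,\qquad m_2=b_2^{p^4},\\ m_{n+1}=m_n^{p^4},\quad\ell_n=\lfloor\sqrt2H_nm_n\rfloor\quad(n\geq2),\qquad M_n=b_n\ell_n\quad(n\geq1).\end{gather*}
For all $n\geq1$ we have the following facts, which will be used without comment:
$$C^n+\log m_{n+1}\leq H_{n-1}\leq b_n^{1/p},\qquad m_{n+1}\geq b_{n+1}^{p^4},\qquad\frac{\log m_n}{\log b_n}\to\infty.$$

\noindent Define bases $(\bK_{n-1},\bL_n,\bK_n)$ of $\Z^3$ inductively by
\begin{equation}\label{basis}\begin{pmatrix}\bK_{n-1}\\ \bL_n\end{pmatrix}=\begin{pmatrix}b_{n+1}&b'\\b'&b''\end{pmatrix}\begin{pmatrix}\bU\\ \bU'\end{pmatrix},\qquad\begin{array}{l}\bU=\bL_{n+1}+\ell_{n+1}\bK_n,\\ \bU'=\bK_{n+1}+m_{n+1}\bK_n,\end{array}\end{equation}
where $b''<b'<b_{n+1}$ are consecutive Fibonacci numbers. The sets of $\alpha$ such that $\omega\geq0$ on the $n$-th basis are nested triangles. Fix $\alpha$ in their intersection and put
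$$\lambda_n=\omega(\bK_n),\qquad\eta_n=\lambda_{n-1}b_n^{-4}.$$
For $K=\xi_nK_{n-1}+\zeta_nK_n\in\R^2$, let
$$w_n(K)=|\xi_n|/M_n+|\zeta_n|,\qquad\Omega_n=\{K\in\Z^2:\ w_n(K)\leq b_n\}.$$
Finally let $\varpi$ be the linear form on $\R^2$ with $\varpi(K_0)=\varpi(K_1)=1$.

\begin{lem}\label{arith} The vector $\alpha$ is diophantine. For all $n\geq1$, with $b=b_n$ and $\lambda=\lambda_{n-1}$:
\begin{enumerate}
\item $M_{n+1}\leq\lambda/\lambda_n\leq2M_{n+1}$, $\ m_{n+1}\leq1/\lambda_n\leq m_{n+1}^2$, and $w_{n+1}\leq w_n/2$.
\item If $K\in\Z^2\setminus\Z K_n$ and $w_n(K)\leq4b$, then $|K\cdot\alpha|_\T\geq c\lambda b^{-2}$.
\item For all $\xi\in\R$ and $x\in\T$ there is $K\in\Z^2$ with
$$|\xi_n(K)-\xi|\leq Cb^{-1/2}M_n,\qquad\zeta_n(K)\in[2,3],\qquad|K\cdot\alpha-x|_\T\leq Cb^{-1/2}\lambda.$$
\item $1\leq|\varpi(K_n)|\leq2m_n|\varpi(K_{n-1})|$. If $|\varpi(k)|\leq b$ and $w_n(k)\leq10$, then $|k|\leq b^3$.
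\item There is an integer $q_{n+1}\asymp b_{n+1}/\lambda$ such that $|q_{n+1}K\cdot\alpha|_\T\leq Cw_n(K)/H_{n+1}$ for all $K\in\Z^2$.
\end{enumerate}
\end{lem}

\dem By \eqref{basis}, $\omega(\bL_n)\leq\lambda_{n-1}$ and $\lambda_n\leq\lambda_{n-1}$ for all $n$. Hence $c\leq\lambda_0\leq1$, and the first row of \eqref{basis} gives the bounds on $\lambda_n$ in 1. The number $\beta=\omega(\bL_n)/\lambda$ lies between $b'/b_{n+1}$ and $b''/b'$, so it is within $Cb_{n+1}^{-2}$ of $(\sqrt5-1)/2$.

Write $\mathbf e=q_n(\bL_n+a_n\bK_{n-1}+a'_n\bK_n)$. Then $q_n=|\det(K_{n-1},K_n)|$ and $L_n=-a_nK_{n-1}-a_n'K_n$. Substituting \eqref{basis} gives
$$\frac{q_{n+1}}{q_n}=b'+b_{n+1}a_n,\qquad0<a'_{n+1}\leq1,\qquad a_{n+1}=\ell_{n+1}+a'_{n+1}m_{n+1}+a_n'\frac{q_n}{q_{n+1}}.$$
Thus $a_n\asymp\ell_n$ and $a'_n\leq C$. Since $\bU'=\pm(b'\bK_{n-1}-b_{n+1}\bL_n)$,
\begin{equation}\label{three}K_{n+1}=\pm\frac{q_{n+1}}{q_n}K_{n-1}-(m_{n+1}+O(b_{n+1}))K_n,\qquad\frac{q_{n+1}}{q_n}\asymp\frac{b_{n+1}}{b_n}M_n.\end{equation}
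Testing on $M_nK_{n-1}$ and on $K_n$, we get $w_{n+1}\leq w_n/2$ and $|\xi_{n+1}|\leq m_{n+1}w_n$. This ends the proof of 1.

Next, $1=\omega(\mathbf e)\asymp q_{n+1}\ell_{n+1}\lambda_n$. By Cramer's rule, $q_{n+1}K\cdot\alpha\equiv q_{n+1}(\xi_{n+1}\lambda_n+\zeta_{n+1}\lambda_{n+1})$ modulo $1$. This proves 5.

By \eqref{three} and induction, $|\varpi(K_n)/\varpi(K_{n-1})|\in[m_n/2,2m_n]$ and $|K_n|\leq C^n|\varpi(K_n)|$. Splitting $k$ along $K_{n-1}$ and $\ker\varpi$ gives
$$|k|\leq C^n\Big(|\varpi(k)|+|\zeta_n(k)|\frac{q_n}{|\varpi(K_{n-1})|}\Big),\qquad\frac{q_n}{|\varpi(K_{n-1})|}\leq C^n\prod_{i\leq n}b_iH_{i-1}\leq b^2.$$
This proves 4.

The forms $(\xi_n,\zeta_n,\omega/\lambda)$ are coordinates on $\R^3$, in which
$$\bK_{n-1}=(1,0,1),\qquad\bL_n=(-a_n,-a_n',\beta),\qquad\bK_n=(0,1,\lambda_n/\lambda).$$
Any point of $\R^3$ is approximated by a lattice point with errors $O(\ell_n),O(1),O(1)$. Adding $i\bK_{n-1}+j\bL_n$ with $i,j=O(b^{1/2})$ reduces the last error to $O(b^{-1/2})$. Adding $m\bK_n$ with $m=O(b^{1/2})$ then adjusts $\zeta_n$. This proves 3.

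For $\bK=i\bK_{n-1}+j\bL_n+m\bK_n$ one has $\omega(\bK)/\lambda=\xi_n+\zeta_n\lambda_n/\lambda+j(a_n+\beta+a_n'\lambda_n/\lambda)$. This bounds $j$, then $m$, then $i$:
\begin{equation}\label{coord}|\omega(\bK)|\leq\lambda\ \Rightarrow\ |i|+|j|+|m|\leq Cb(1+w_n(K)).\end{equation}
In 2 we may thus assume that these coefficients are $O(b^2)$. As $(i,j)\neq0$, we have $|i+j\beta|\geq cb^{-2}$, which proves 2.

Finally let $K\neq0$, and let $n\geq1$ be minimal with $m_{n+1}\geq|K|^{10}$. Suppose that a lift satisfies $|\omega(\bK)|<\lambda_n$. By \eqref{coord}, $\bK=j'\bU+m'\bU'+m\bK_n$ with coefficients bounded by $Q=Cb_{n+1}^2|K|$, and necessarily $(j',m')\neq0$. Then
$$\frac{|\omega(\bK)|}{\lambda_n}\geq m_{n+1}|\sqrt2H_{n+1}j'+m'|-CQ\geq\frac{m_{n+1}}{3H_{n+1}Q}-CQ>1,$$
a contradiction. Hence $|K\cdot\alpha|_\T\geq m_{n+1}^{-2}$, and $\alpha$ is diophantine with exponent $20p^4$. $\Box$

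\bigskip
\noindent We shall need the following consequence of property 2. Let $\mathcal N_n$ be the $20\eta_n$-neighbourhood of $\{K\cdot\alpha:\ w_n(K)\leq2b_n\}$ in $\T$. Each class of $K$ modulo $K_n$ contributes an arc of length at most $50\eta_n$, and different classes are $c\lambda_{n-1}b_n^{-2}$-separated. So
\begin{equation}\label{thin}\mathcal N_n\text{ has relative measure at most }Cb_n^{-2}\text{ in each arc of length }\geq\lambda_{n-1}.\end{equation}

\section{Construction of the potential}

The potential will be random. We fix the energy and estimate probabilities; Fubini's theorem will then give a large set of energies.

\bigskip
\Def A point $x\in\T$ is \textit{clear at level $i$} if $|K\cdot\alpha-x|_\T\geq\eta_i$ for all $K\in\Omega_i$. Let $\cK_n$ be the set of $k\in\Z^2\setminus\{0\}$ such that $|k|\leq b_n^3$, $w_n(k)\leq10$, and $k\cdot\alpha$ is clear at all levels $i<n$.

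\bigskip
\noindent The set $\cK_n$ is symmetric and has at most $9b_n^6$ elements. Put
$$f_n=\eta_n^{1/2}b_n^{-p}\sum_{k\in\cK_n}z_{n,k}e_k,\qquad V_n=\sum_{i=1}^n(f_i+\gamma_i),\qquad V=\lim V_n.$$
Here $z_{n,k}=\overline{z_{n,-k}}$ is uniform in the unit disc, $\gamma_n$ is uniform in $[0,\eta_nb_n^{-p}]$, and these variables are otherwise independent. Since $\eta_n\leq1/m_n$,
$$\|f_n+\gamma_n\|_{C^k}\leq C_km_n^{-1/2}b_n^{6+3k-p}.$$
So every realization satisfies $V\in C^\infty$, $\|V\|_{C^r}<\varepsilon$ and $\|V-V_n\|_{C^0}\leq\lambda_n^{1/2}$.

\bigskip
\noindent For $E\in\mathcal J$, a constant $B_1\in SU(1,1)$, continuous in $E$, conjugates $A_{E,0}$ to $\Lambda(\rho_1)$, where $2\cos2\pi\rho_1=E$. Let $\mathcal J'$ be the set of $E\in\mathcal J$ with $2\rho_1,4\rho_1\notin\mathcal N_1$. By \eqref{thin}, $\mathcal J\setminus\mathcal J'$ has measure at most $Cb_1^{-2}$. Errors will be compared with $\nu_n=(\eta_n/H_n)^{10}$; note that
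\begin{equation}\label{negl}e^{-b_n/4}\leq\nu_{n+1}\lambda_n^2.\end{equation}

\begin{prop}\label{ind} Let $E\in\mathcal J'$. There are decreasing events $\cA_n$, with $\mathbb P(\cA_1)=1$ and $\mathbb P(\cA_n\setminus\cA_{n+1})\leq Cb_n^{-1/2}$, and on $\cA_n$ there are
\begin{itemize}
\item a number $\rho_n$ and analytic maps $B_n:\T^2\to SU(1,1)$, $T_n:\T^2\to\mathbb A$,
\item a function $\Gamma_n:\T\to[1,\infty]$,
\end{itemize}
all determined by the random variables of index less than $n$, with the following properties. Here $G_n=B_n^{-1}\mathsf NB_n$, $b=b_n$, $H=H_{n-1}$, $\lambda=\lambda_{n-1}$, and masses and positions refer to $w_n$ and $\rho_n$.
\begin{itemize}
\item[(P1)] $B_n$ conjugates $A_{E,V_{n-1}}$ to $\Lambda(\rho_n)(Id+T_n)$, with $|T_n|\leq\nu_n$, and $\sup\|B_n\|\leq\|B_1\|\prod_{i<n}(1+b_i^{-1})$.
\item[(P2)] $2\rho_n,4\rho_n\notin\mathcal N_n$.
\item[(P3)] $\|G_n\|_{\lambda,x}\leq H\lambda^{-1/2}$ for all $x$. If $x$ is clear at all levels less than $n$, then $\|G_n\|_{\lambda,x}\leq H\,\Gamma_n(x)^4$.
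\item[(P4)] $\Gamma_n(k\cdot\alpha)\leq b^{16}$ for all $k\in\cK_n$.
\item[(P5)] There is a set $\cS_n\subset\Z^2$ such that $\varpi(\cS_n)$ comes within $b$ of each point of an interval of length $M_n|\varpi(K_{n-1})|/H$. Each $S\in\cS_n$ satisfies $w_n(S)\leq\frac14$ and, with $x_S=S\cdot\alpha-2\rho_n$:
\begin{itemize}
\item[(a)] $|(\hat G_n)_{+-}(S)|\geq\lambda^{1/2}/H$ and $\|G_n\|_{\lambda,x_S}\leq H$;
\item[(b)] the modes of $G_n$ other than $(+,-,S)$ with position within $\lambda/H$ of $x_S$ have total mass at most $\nu_n$;
\item[(c)] all points within $\lambda$ of $x_S$ are clear at all levels less than $n$.
\end{itemize}
\end{itemize}
\end{prop}

\noindent After conjugation by $B_n$, a perturbation $f$ of the potential becomes $fG_n$. Properties (P3) and (P4) bound its effect from above, and (P5) bounds it from below.

\bigskip
\dem Since $G_n$ is nilpotent and $B_n$ is bounded, we shall always have
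\begin{equation}\label{sign}G_n=\begin{pmatrix}is&v\\ \bar v&-is\end{pmatrix},\qquad c\leq|s|=|v|\leq C,\end{equation}
with $s$ real. By continuity, $s$ has constant sign.

\step{First step} Take $T_1=0$, $\Gamma_1=1$ and $\cS_1=\{0\}$. The matrix $G_1$ is constant, and the positions $0,\pm2\rho_1$ of its modes are $c$-separated by the choice of $\mathcal J$. All the properties follow.

\step{Induction step} Assume that $\cA_n$ holds. Drop the index $n$ from $B,\rho,T,G,f,\gamma,\eta$, and write $\lambda'=\lambda_n$, $R=\eta/\lambda'\geq m_{n+1}$ and $\delta=b^{80-p}$. By (P3) and \eqref{N1}, $|G|\leq CH/\lambda$.

The map $B$ conjugates $A_{E,V_n}$ to $\Lambda(\rho)(Id+F)$, where
$$F=T+(Id+T)(f+\gamma)G.$$
By \eqref{N1}, \eqref{N2}, (P1), (P3) and (P4),
\begin{equation}\label{sizeF}\|G\|_*\leq CH/\eta,\qquad\|fG\|_*\leq Cb^{73-p},\qquad\|F-(f+\gamma)G\|_*\leq\delta^3.\end{equation}
So $\|F\|_*\leq\delta$ and Proposition \ref{kam} gives $X$ and $Y$. Let $Z_n=(Id+Y)/\sqrt{\det(Id+Y)}$. It has values in $SU(1,1)$, and $|Z_n-Id|\leq C\kappa\delta\leq b^{-1}$. The map $BZ_n$ conjugates $A_{E,V_n}$ to $\Lambda(\rho)(Id+\cR X)/\sqrt{\det(Id+\cR X)}$.

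By (P2) and Lemma \ref{arith}(2), the resonant modes with $K\in\Omega_n$ are exactly the diagonal ones with $K\in\Z K_n$. Their sum in $\cR X$ has the form $\mathrm{diag}(a,\bar a)(K_n\cdot\theta)$. The remaining modes of $\cR X$ have mass at most $e^{-b/2}$ for the weight $w_n/2$. Let $\varphi=\varphi_n$ be the Fourier truncation at degree $b$ of $\frac1{2\pi}\arg(1+a)$. Since the total mass is an algebra norm,
\begin{equation}\label{nf}BZ_n\text{ conjugates }A_{E,V_n}\text{ to }\Lambda\big(\rho+\varphi(K_n\cdot\theta)\big)(Id+T'),\qquad\sum_j|\hat\varphi(j)|e^{|j|}\leq C\delta\eta,\end{equation}
where $T'$ has mass at most $Ce^{-b/2}$ for the weight $w_n/2$.

Let $\Psi$ be the trigonometric polynomial with mean zero such that $\Psi(u+\lambda')-\Psi(u)=\varphi(u)-\hat\varphi(0)$. Define
$$\rho_{n+1}=\rho+\hat\varphi(0),\qquad B_{n+1}=BZ_n\Lambda(\Psi(K_n\cdot\theta)),\qquad h=2\Psi'/R.$$
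For $j\neq0$ we have $\eta\hat h(j)=2\hat\varphi(j)(1+O(b\lambda'))$. So Lemma \ref{osc} applies to the coefficients $J_m$ of $e^{-4\pi i\Psi}$. As $R\leq M_{n+1}$, its part 1 shows that $\Lambda(\pm\Psi(K_n\cdot\theta))$ has mass at most $CR$ for the weight $w_{n+1}$. Together with \eqref{negl}, this gives (P1) at rank $n+1$, for all values of the new random variables.

\step{Dependence on $\gamma$} Let $\Phi=2\rho_{n+1}+\eta h$. Fix $f$ and let $\gamma$ vary. Let $\bar s(K_n\cdot\theta)$ be the conditional expectation, given $K_n\cdot\theta$, of the function $s$ in \eqref{sign}. By Proposition \ref{kam}(1) and the first bound in \eqref{sizeF}, the difference quotients of $\Phi(u)$ with respect to $\gamma$ are equal to
$$\bar s(u)/\pi+O\big(\kappa\delta H+b\lambda'H+(\nu_n+e^{-b})|G|\big),$$
uniformly in $u$. The error is $O(b^{-1})$, and $s$ has constant sign. So the maps $\gamma\mapsto\Phi(u)$ and $\gamma\mapsto\rho_{n+1}$ are bi-Lipschitz with constant $C$. Since $\eta b^{-p}\geq\lambda'$, \eqref{thin} shows that (P2) fails at rank $n+1$ with probability at most $Cb_{n+1}^{-2}$.

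Say that $x\in\T$ is \textit{$g$-regular} if there is no $K\in\Omega_n$, no sign and no $u$ such that
\begin{equation}\label{reg}|K\cdot\alpha\mp\Phi(u)-x|_\T\leq g^2\eta\quad\text{and}\quad|h'(u)|\leq g.\end{equation}
Let $g_n(x)\in[0,1]$ be the supremum of such $g\leq1$, and let $\Gamma_{n+1}=\Gamma_n/g_n$.

Fix $x$. If \eqref{reg} holds, then $|K\cdot\alpha\mp2\rho-x|_\T\leq2\eta$. By Lemma \ref{arith}(2), this leaves at most $Cb$ choices of $K$ and the sign, and they do not depend on $\gamma$. Moreover $|K\cdot\alpha\mp\Phi(u_i)-x|_\T\leq3g^2\eta$ at one of $\lceil1/g\rceil$ equally spaced points $u_i$. Each of these conditions confines $\gamma$ to a set of measure at most $Cg^2\eta$. Therefore, conditionally on the previous steps,
$$\mathbb P(g_n(x)<g)\leq Cb^{p+1}g,\qquad\mathbb E\big(g_n(x)^{-1/2}\big)\leq Cb^{p+1}.$$
The same bound holds at each earlier step, so successive conditioning gives
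$$\mathbb E\big(1_{\cA_n}\Gamma_{n+1}(x)^{1/2}\big)\leq\prod_{i\leq n}Cb_i^{p+1}\leq H_n.$$
The set $\cK_{n+1}$ is not random. By Markov's inequality, the probability that $\cA_n$ holds and (P4) fails at rank $n+1$ is at most $9b_{n+1}^6\cdot H_nb_{n+1}^{-8}\leq b_{n+1}^{-1}$.

\step{The new angle is not constant} We show that, with conditional probability at least $1-Cb^{-1/2}$,
\begin{equation}\label{amp}|\hat\varphi(1)|\geq\eta b^{-3p}.\end{equation}
Fix $\gamma$, and let $F_0=(f+\gamma)G$. Let $\Delta$ be the part of $\cR F_0$ with $K\in\Omega_n$, and put $\Pi(U)=\frac1{4\pi i}(\hat U_{++}(K_n)-\hat U_{--}(K_n))$. By Proposition \ref{kam}(2), \eqref{sizeF} and the expansion of the logarithm,
\begin{equation}\label{poly}\hat\varphi(1)=P+O(\eta\kappa^2\delta^3),\qquad P=\Pi\big(F_0+F_0\,\cL F_0-(\cL F_0)^+\cR F_0-\tfrac12\Delta^2\big).\end{equation}
This $P$ is a polynomial of degree at most 2 in the variables $z_k=z_{n,k}$. We look for one large coefficient.

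Write the centre of the interval in (P5) as $\xi\varpi(K_{n-1})$; then $|\xi|\leq2M_n$. Apply Lemma \ref{arith}(3) to $\xi$ and $2\rho$. It gives $K$ with $w_n(K)\leq6$ and $\zeta_n(K)\in[2,3]$, such that $\varpi(K)$ and $\varpi(K-K_n)$ both lie in that interval. Using (P2) for the lower bound, $x=K\cdot\alpha-2\rho$ satisfies
$$20\eta\leq|x|_\T\leq Cb^{-1/2}\lambda.$$
Choose $S,S'\in\cS_n$ such that $k=K-S$ and $k'=K-K_n-S'$ satisfy $|\varpi(k)|,|\varpi(k')|\leq b$. The points $-k\cdot\alpha$ and $-k'\cdot\alpha$ are within $\lambda$ of $x_S$ and $x_{S'}$ respectively. By (P5)(c) and Lemma \ref{arith}(4), $k,k'\in\cK_n$. Also $\zeta_n(k)>\zeta_n(k')>0$, so $k\neq\pm k'$.

The coefficient of $z_k\bar z_{k'}$ in $P$ is $\eta b^{-2p}$ times a bilinear expression in $U=e_kG$ and $U'=e_{-k'}G$. By (P5)(b), $U$ is the sum of three parts:
\begin{itemize}
\item a main mode $(+,-,K)$, with position $x$ and coefficient $\hat G_{+-}(S)$;
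\item a far part, with positions at distance at least $\lambda/2H$ from $0$;
\item a remainder of mass at most $C\nu_n$.
\end{itemize}
Since $G$ is $\mathbb A$-valued, $U'$ splits in the same way. Its main mode is $(-,+,K_n-K)$, with position $\lambda'-x$ and coefficient $\overline{\hat G_{+-}(S')}$.

The remainders contribute at most $C\nu_n|G|/\eta\leq1$. The other parts have no resonant mode, so they contribute only through $\Pi(U\,\cL U'+U'\,\cL U)$. In this expression, the positions of the two factors must add up to $\lambda'$. Hence a main mode cannot be paired with a far part. By the Cauchy--Schwarz inequality and (P5)(a), the two far parts contribute at most $CH\|U\|_{\lambda,0}\|U'\|_{\lambda,0}\leq CH^3$. The contribution of the two main modes has modulus
$$\frac{|\hat G_{+-}(S)\hat G_{+-}(S')|}{4\pi}\left|\frac1{e^{2\pi i(\lambda'-x)}-1}-\frac1{e^{2\pi ix}-1}\right|\geq\frac{c\lambda}{H^2|x|_\T}\geq\frac{cb^{1/2}}{H^2}.$$
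This term dominates, so the coefficient has modulus at least $\eta b^{-2p}$. The monomial $z_k\bar z_{k'}$ is orthogonal to the other monomials of degree at most 2. Hence $\|P\|_{L^2}\geq\frac12\eta b^{-2p}$.

We now use the inequality of Carbery and Wright \cite{CW}: for the uniform probability on a convex body of any dimension, a non-zero real polynomial $Q$ of degree at most 2 satisfies $\mathbb P(|Q|\leq t\|Q\|_{L^2})\leq Ct^{1/2}$. Applied to the real or imaginary part of $P$, it gives $|P|\geq c\eta b^{-2p-1}$ with probability at least $1-Cb^{-1/2}$. The error in \eqref{poly} is at most $\eta b^{241-3p}$, so \eqref{amp} follows.

\medskip
Let $\cA_{n+1}$ be the part of $\cA_n$ where \eqref{amp} holds, together with (P2) and (P4) at rank $n+1$. Its probability satisfies the required bound. It remains to prove (P3) and (P5) on it.

\step{Upper bounds for $G_{n+1}$} Let $G'=Z_n^{-1}GZ_n$. By Proposition \ref{kam}(3) and \eqref{N2},
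\begin{equation}\label{Gp}\|G'\|_{\eta,x}\leq Cb^2\|G\|_{\lambda,x},\qquad\|G'-G\|_{\eta,x}\leq C\kappa\delta b^2\|G\|_{\lambda,x}.\end{equation}
As $|\rho_{n+1}-\rho|\leq C\delta\eta$, these bounds remain true if positions on the left refer to $\rho_{n+1}$.

The function $G_{n+1}$ has the same diagonal as $G'$, and its off-diagonal entries are those of $G'$ multiplied by $e^{\mp4\pi i\Psi(K_n\cdot\theta)}$. Let $\tilde G$ be the function obtained in this way when one keeps only the modes of $G'$ with $K\in\Omega_n$, and only the $J_m$ with $|m|\leq R$. By $w_{n+1}\leq w_n/2$, Lemma \ref{osc}(1) and \eqref{negl},
\begin{equation}\label{trunc}G_{n+1}-\tilde G\text{ has mass at most }\nu_{n+1}\text{ for the weight }w_{n+1}.\end{equation}

An off-diagonal mode of $G'$ with position $y$ and mass $a$ gives modes of $\tilde G$ with positions $y\pm m\lambda'$ and masses at most $Ca|J_m|$. These positions lie within $\eta$ of $y$ and are $\lambda'$-separated. The same description holds for a diagonal mode, with $(J_m)$ replaced by the unit mass at $m=0$. Let $W(x)^2$ be the maximum, over the modes of $G'$ with $K\in\Omega_n$, of
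\begin{equation}\label{W}(\eta+|y-x|_\T)\sum_{|m|\leq R}\frac{|J_m|^2}{\lambda'+|y\pm m\lambda'-x|_\T}.\end{equation}
Group the modes of $G'$ according to the arc of scale $\eta$ which contains $y$. Within a group, use the triangle inequality. The contributions of different groups have supports with bounded overlap, so their squared norms add, up to a constant. With \eqref{Gp} and \eqref{trunc}, we obtain
\begin{equation}\label{prop}\|G_{n+1}\|_{\lambda',x}\leq CW(x)\|G'\|_{\eta,x}+1\leq CW(x)b^2\|G\|_{\lambda,x}+1.\end{equation}

The quantity \eqref{W} is at most $3$ if $|y-x|_\T\geq2\eta$, and at most $3R$ otherwise. Since $Rb^4=\lambda/\lambda'$, the first part of (P3) follows at rank $n+1$.

Suppose now that $x$ is clear at level $n$ and $g$-regular. For diagonal modes, \eqref{W} is at most $2$. For the others, the terms with $|y\pm m\lambda'-x|_\T>g^2\eta/2$ contribute at most $Cg^{-2}$. For the remaining terms, use the identity
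\begin{equation}\label{ident}K\cdot\alpha\mp\Phi(u)-x=(y\pm m\lambda'-x)\mp\eta\,(h(u)+m/R).\end{equation}
It shows that $m$ satisfies the hypothesis of Lemma \ref{osc}(2), so these terms contribute at most $Cg^{-8}\log R$. Hence
\begin{equation}\label{Wreg}W(x)\leq CH\,g_n(x)^{-4}\qquad\text{if $x$ is clear at level $n$}.\end{equation}
With \eqref{prop}, this gives the second part of (P3) at rank $n+1$.

\step{Lower bounds for $G_{n+1}$} By \eqref{amp}, Lemma \ref{osc}(3) applies with $g=b^{-4p}$. Let $\cS_{n+1}=\cS_n+\cM K_n$.

Suppose $n\geq2$. The gaps of $\varpi(\cM K_n)$ are at most $2b^{16p}m_n|\varpi(K_{n-1})|$. This is less than the length of the interval in (P5), because $M_n\geq H_nm_n$. So the translates of that interval by $\varpi(\cM K_n)$ cover an interval of length at least
$$\tfrac12g^2R\,|\varpi(K_n)|\geq M_{n+1}|\varpi(K_n)|/H_n.$$
If $n=1$, then $\varpi(\cS_2)=\cM$ has the required diameter and has gaps at most $b_2$. In both cases the first assertion of (P5) holds.

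Let $S^*=S+mK_n$ with $S\in\cS_n$ and $m\in\cM$, and let $x^*=S^*\cdot\alpha-2\rho_{n+1}$. Then $w_{n+1}(S^*)\leq\frac18+R/M_{n+1}\leq\frac14$ and $|x^*-x_S|_\T\leq\eta/2$. By (P2) and Lemma \ref{arith}(2), the only modes with $K\in\Omega_n$ and position within $10\eta$ of $x^*$ are of the form $(+,-,S+jK_n)$, with $|j|\leq2b$. This has three consequences.
\begin{itemize}
\item Points within $\lambda'$ of $x^*$ are clear at level $n$. They are clear at lower levels by induction. This is (c).
\item The only mode of $\tilde G$ within $\lambda'/2$ of $x^*$ is $(+,-,S^*)$. With \eqref{trunc}, this gives (b).
\item By \eqref{ident}, the inequality $2b/R\leq g^2$ and the last property of $\cM$, the point $x^*$ is $g$-regular. By \eqref{prop} and \eqref{Wreg}, $\|G_{n+1}\|_{\lambda',x^*}\leq CH^2b^{16p+2}\leq H_n$.
\end{itemize}
Finally, $(\hat G_{n+1})_{+-}(S^*)=\sum_j\hat G'_{+-}(S+jK_n)J_{m-j}$. Its modulus is at least
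$$|J_m|\Big(|\hat G'_{+-}(S)|-\sum_{j\neq0}e^{|j|/2}|\hat G'_{+-}(S+jK_n)|\Big).$$
Recall that $w_n(S+jK_n)\geq|j|-\frac14$. The terms with $|j|>R$ thus add up to at most $Ce^{-R/2}|G|$. The others have positions within $\eta$ of $x_S$. There, $G'-G$ has mass at most $C\kappa\delta H\lambda^{1/2}$, by \eqref{N1} and \eqref{Gp}, while $G$ is described by (a) and (b). So the bracket is at least $\lambda^{1/2}/2H$, and
$$|(\hat G_{n+1})_{+-}(S^*)|\geq\frac{(\lambda/R)^{1/2}}{4H}\geq\frac{\lambda'^{1/2}}{H_n}.$$
This proves (a) and completes the induction. $\Box$

\section{Application: bounded cocycles without Bloch waves}\label{appli}

We now prove Theorem \ref{main}. The events $\cA_n$ are jointly measurable in $E$ and the random variables, and $\sum_nCb_n^{-1/2}$ is as small as we wish. By Fubini's theorem, there is a realization $V$ for which the set $\mathcal E$ of energies $E\in\mathcal J'$ such that all the $\cA_n$ occur has measure greater than $4-\varepsilon$. Let $E\in\mathcal E$ and $A=A_{E,V}$.

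\step{Convergence} Rotations are unitary, so $B_{n+1}B_{n+1}^*=B_nZ_nZ_n^*B_n^*$. Since $|Z_n-Id|\leq b_n^{-1}$, the matrices $B_nB_n^*$ converge uniformly to a continuous positive definite $\mathsf P:\T^2\to SU(1,1)$. Passing to the limit in (P1) gives $A\mathsf PA^*=\mathsf P(\cdot+\alpha)$. Thus $\mathsf P^{1/2}$ conjugates $A$ to a cocycle of rotations, which is assertion 1.

\step{Non-reducibility} Suppose that \eqref{bloch} holds on $\R^2/N\Z^2$. By assertion 1 and ergodicity, $|z|=1$ and $\|\mathsf P^{-1/2}u\|$ is a non-zero constant. Let $q=Nq_{n+1}$ and $n\to\infty$. By Lemma \ref{arith}(5), $q\alpha\to0$ modulo $N\Z^2$, so $u(\cdot+q\alpha)\to u$ in $L^2$. Hence $(A^{(q)}-z^q)u\to0$ and $\det(A^{(q)}-z^q)\to0$ in measure. In other words,
\begin{equation}\label{tr1}\mathrm{tr}\,A^{(q)}-(z^q+z^{-q})\to0\quad\text{in measure.}\end{equation}

We compute the same trace from \eqref{nf}. The map $\tilde B=B_nZ_n$ is uniformly bounded. Its mass for the weight $w_n$ is at most $C^n\prod_{i<n}\lambda_i^{-1}\leq e^{b_n/2}$. Separating the modes inside and outside $\Omega_n$, Parseval's identity and Lemma \ref{arith}(5) give
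$$\|\tilde B(\cdot+q\alpha)-\tilde B\|_{L^2}\leq CNb_n/H_{n+1}+Ce^{-b_n/2}\to0.$$
Also $q\leq\lambda_n^{-1/4}$ for large $n$. So $T'$ and $V-V_n$ have an effect $o(1)$ on $q$ iterates, and the Birkhoff sum of length $q$ of $\varphi_n$ over the translation by $\lambda_n$ is $q\varphi_n+O(q^2\lambda_n)$. Therefore
\begin{equation}\label{tr2}\mathrm{tr}\,A^{(q)}(\theta)-2\cos2\pi q\big(\rho_n+\varphi_n(K_n\cdot\theta)\big)\to0\quad\text{in measure.}\end{equation}

The function $\psi=\varphi_n'/\eta_n$ is bounded by $1$ on the strip $|\mathrm{Im}\,t|\leq\frac1{4\pi}$, and $|\hat\psi(1)|\geq b_n^{-3p}$ by \eqref{amp}. If $|\psi|\leq\sigma$ on half of the circle, the two-constants theorem gives $|\psi|\leq\sigma^{c_0}$ on the line $\mathrm{Im}\,t=\frac1{8\pi}$, with $c_0$ absolute, and then $|\hat\psi(1)|\leq2\sigma^{c_0}$. So for $\sigma=b_n^{-Dp}$, we have $|\psi|>\sigma$ on a set of measure at least $\frac12$.

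As $|\psi'|\leq1$ on $\T$, there is a union $\mathcal I_n$ of $O(1/\sigma)$ arcs, of measure at least $\frac12$, on which $|\psi|\geq\sigma/2$. For each integer $j\neq0$, integration by parts gives
$$\Big|\int_{\mathcal I_n}e^{2\pi ijq\varphi_n(t)}dt\Big|\leq\frac C{q\eta_n\sigma^2}\leq\frac{Cb_n^{2Dp+4}}{b_{n+1}}\to0.$$
Thus $q\varphi_n$ becomes equidistributed modulo 1 on $\mathcal I_n$. The cosine in \eqref{tr2} is then not close in measure to any constant, which contradicts \eqref{tr1}. This proves assertion 2 for $d=2$.

\step{More frequencies} For $d>2$, take a product of open sets contained in $\mathcal U$ and make the construction in the first two variables. The vector $(\alpha,\alpha')$ is diophantine for almost every $\alpha'\in\T^{d-2}$, and assertion 1 is unchanged. As above, a Bloch wave would be bounded. Any of its non-zero Fourier coefficients in the last $d-2$ variables would then be a Bloch wave over $\alpha$. So assertion 2 holds for all $d\geq2$.

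\step{The fibered rotation number} Fix a diophantine exponent $\tau>d$ of the frequency. By Deift and Simon \cite{DeS}, the fibered rotation number has a non-zero derivative at almost every energy where the Lyapunov exponent vanishes. It is therefore diophantine with respect to $\alpha/2$, and so to $\alpha$, for almost every $E\in\mathcal E$. We remove the other energies from $\mathcal E$.

We use the discrete-time form of the local theorem \cite[Theorem 1.2]{Ch} given in \cite[Theorem 1.1]{CLW}. It states that, for $k>14\tau+2$, every constant in $SL(2,\R)$ has a $C^k$-neighbourhood in which all cocycles with a diophantine rotation number are reducible. If $A$ were almost reducible in $C^k$, this theorem, applied on the double torus, would make it reducible on a finite cover. That contradicts assertion 2, and Theorem \ref{main} is proved. $\Box$

\bigskip
\noindent\textbf{Proof of Corollary \ref{spec}:} On a Borel set of energies at which all solutions are bounded, the maximal spectral measure is equivalent to Lebesgue measure \cite{Si}. If $\psi\in\ell^2(\Z^d)$ were an eigenvector of a dual operator with eigenvalue $E$, then, with $v=\sum\psi_ke_k$, the map $\theta\mapsto(v(\theta),e^{-2\pi ix}v(\theta-\alpha))$ would satisfy \eqref{bloch} with $z=e^{2\pi ix}$. $\Box$

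\begin{thebibliography}{99}
\bibitem{AnK} D.V. Anosov, A.B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \textit{Trans. Moscow Math. Soc.} 23 (1970).
\bibitem{AF} F. Argentieri, B. Fayad, Reducibility without KAM, arXiv:2305.16977.
\bibitem{Av} A. Avila, On the Kotani--Last and Schr\"odinger conjectures, \textit{J. Amer. Math. Soc.} 28 (2015).
\bibitem{AFK} A. Avila, B. Fayad, R. Krikorian, A KAM scheme for $SL(2,\R)$ cocycles with Liouvillean frequencies, \textit{Geom. Funct. Anal.} 21 (2011).
\bibitem{AK} A. Avila, R. Krikorian, Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles, \textit{Ann. of Math.} 164 (2006).
\bibitem{Bo} J. Bourgain, On the spectrum of lattice Schr\"odinger operators with deterministic potential II, \textit{J. Anal. Math.} 88 (2002).
\bibitem{Ca} A. Cai, The absolutely continuous spectrum of finitely differentiable quasi-periodic Schr\"odinger operators, arXiv:2103.15525.
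\bibitem{CCYZ} A. Cai, C. Chavaudret, J. You, Q. Zhou, Sharp H\"older continuity of the Lyapunov exponent of finitely differentiable quasi-periodic cocycles, \textit{Math. Z.} 291 (2019).
\bibitem{CG} A. Cai, L. Ge, Reducibility of finitely differentiable quasi-periodic cocycles and its spectral applications, arXiv:1712.09041.
\bibitem{CLW} A. Cai, H. Lv, Z. Wang, Quantitative reducibility of $C^k$ quasi-periodic cocycles, arXiv:2403.09132.
\bibitem{CW} A. Carbery, J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$, \textit{Math. Res. Lett.} 8 (2001).
\bibitem{Ch} C. Chavaudret, Almost reducibility for finitely differentiable $SL(2,\R)$-valued quasi-periodic cocycles, arXiv:1011.1765.
\bibitem{DeS} P. Deift, B. Simon, Almost periodic Schr\"odinger operators III. The absolutely continuous spectrum in one dimension, \textit{Comm. Math. Phys.} 90 (1983).
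\bibitem{DiS} E.I. Dinaburg, Ya.G. Sinai, The one-dimensional Schr\"odinger equation with a quasi-periodic potential, \textit{Funct. Anal. Appl.} 9 (1975).
\bibitem{El} L.H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, \textit{Comm. Math. Phys.} 146 (1992).
\bibitem{FK1} B. Fayad, R. Krikorian, Rigidity results for quasiperiodic $SL(2,\R)$-cocycles, \textit{J. Mod. Dyn.} 3 (2009).
\bibitem{FK2} B. Fayad, R. Krikorian, Some questions around quasi-periodic dynamics, arXiv:1809.10375.
\bibitem{HY} X. Hou, J. You, Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems, \textit{Invent. Math.} 190 (2012).
\bibitem{KXZ} N. Karaliolios, X. Xu, Q. Zhou, Anosov--Katok constructions for quasi-periodic $SL(2,\R)$ cocycles, arXiv:2012.11069.
\bibitem{Kr} R. Krikorian, Reducibility, differentiable rigidity and Lyapunov exponents for quasi-periodic cocycles on $\T\times SL(2,\R)$, arXiv:math/0402333.
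\bibitem{Si} B. Simon, Bounded eigenfunctions and absolutely continuous spectra for one-dimensional Schr\"odinger operators, \textit{Proc. Amer. Math. Soc.} 124 (1996).
\end{thebibliography}

\end{document}
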